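\documentclass[a4paper]{amsart}

\usepackage{amsmath,amsthm,amssymb}
\usepackage{tikz-cd}
\usepackage[T1]{fontenc}
\usepackage{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem*{theorem*}{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{corollary}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newtheorem{example}[equation]{Example}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\pp}[1]{\langle #1\rangle}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Spec}{Spec}
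\DeclareMathOperator{\Ind}{Ind}

\title{Topological T-Duality with Arbitrary Singular Fibers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Topological T-duality identifies the K-theory of a torus bundle with that of the dual bundle.
The torus fibrations found on Calabi--Yau spaces usually have singular fibers, where the T-duality transformation is not defined.
We prove that its conclusion survives for algebraic fibrations: two Calabi--Yau manifolds or orbifolds whose generic fibers are dual abelian varieties have isomorphic integral topological K-theory.
This holds in every dimension and with no hypothesis on the singular fibers.
It covers dual holomorphic Lagrangian fibrations with rational sections, and in fiber dimension zero it gives the McKay correspondence in integral K-theory for every projective crepant resolution.
\end{abstract}

\maketitle
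\tableofcontents

\section{Introduction}

A bundle of tori $A\to B$ with a section has a dual bundle $\hat A\to B$, and their fiber product carries the Poincar\'e line bundle $\cP$.
\[
\begin{tikzcd}[column sep={4em,between origins},row sep=1em]
 & A\times_B\hat A \arrow[ld,"p",swap]\arrow[rd,"\hat p"] & \\
A\arrow[rd] & & \hat A\arrow[ld]\\
 & B &
\end{tikzcd}
\]
When the tori are complex, the T-duality transformation
\[
K^*(A)\longrightarrow K^*(\hat A),\qquad x\longmapsto \hat p_!(\cP\otimes p^*x),
\]
is an isomorphism of degree zero.
Topological T-duality studies this map and its twisted relatives \cite{BEM,BS,BRS}.
Dove and Schick \cite{DS} developed the equivariant theory for circle bundles.
They point to mirror symmetry, in the form proposed by Strominger, Yau and Zaslow \cite{SYZ}, as a principal goal of that theory.

What stands in the way is that a torus fibration on a Calabi--Yau space is seldom a bundle.
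Its singular fibers may be reducible, non-reduced or of excess dimension, and the total space may have orbifold points.
There is no general way to extend $\cP$ over such fibers, and they have not been classified.
Our main result says that, for algebraic fibrations, they do not affect the outcome:

\begin{theorem*}[Theorem \ref{thm:main}]
Let $X$ and $\hat X$ be smooth complex projective varieties, or projective orbifolds, with trivial canonical bundles.
Suppose that they admit rational maps to a variety $B$ whose generic fibers are birational to dual abelian varieties over $\C(B)$.
Then
\[
K^0(X)\cong K^0(\hat X)\quad\text{and}\quad K^1(X)\cong K^1(\hat X).
\]
\end{theorem*}

These are the integral groups, torsion included, and the K-theory of an orbifold is equivariant K-theory.
The statement is false for integral cohomology; see Example \ref{ex:kernel}.
We prove it more generally for spaces that are proper over a quasi-projective base, and for K-theory with supports.
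It then compares the singular fibers one at a time.
Holomorphic Lagrangian fibrations become special Lagrangian after a hyperk\"ahler rotation, so in the hyperk\"ahler case this is a statement about SYZ mirror pairs.

The case of zero-dimensional fibers needs no Calabi--Yau hypothesis and is a step in the proof.

\begin{theorem*}[Corollary \ref{cor:mckay}]
K-equivalent orbifolds have isomorphic integral K-theory.
In particular, if $\Gamma\subset SL_n(\C)$ is finite and $Y\to\C^n/\Gamma$ is a projective crepant resolution, then $K^0(Y)\cong R(\Gamma)$ as abelian groups and $K^1(Y)=0$.
\end{theorem*}

We do not attempt to extend the Poincar\'e bundle.
Instead we use an Euler characteristic that can be computed by cutting a space into pieces and that still remembers the torsion in K-theory.
A weighted form of it is invariant under crepant birational maps.
This lets us replace the given fibrations by toroidal ones over an orbifold base.
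On each boundary stratum the weighted Euler characteristic reduces to a sum of twisted equivariant torus bundles, indexed by the finite subgroups of a discrete Heisenberg group extended by the monodromy.
Twisted equivariant T-duality then matches the two sums term by term.

The result has three limitations.
The isomorphism is obtained from an identity in a Grothendieck group, so it is not canonical and we do not produce a kernel for it.
The fibrations must have rational sections, and we do not allow an H-flux on $X$ or $\hat X$, although twists appear in the proof.
Finally, special Lagrangian fibrations that are not algebraic in some complex structure lie outside our method.

\section{Background on T-Duality with Singular Fibers}

Gross \cite{Gross} constructed dual torus fibrations with singular fibers on six-manifolds.
Treumann \cite{Treumann} discusses the expectation that mirror spaces have isomorphic K-theory, and identifies the extension of $\cP$ over the singular fibers as the main obstacle to proving it.

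For algebraic fibrations one expects more, namely an equivalence of derived categories extending that of Mukai \cite{Mukai}.
It has been constructed for suitable threefolds by Bridgeland and Maciocia \cite{BM}, for compactified Jacobians of integral planar curves by Arinkin \cite{Arinkin}, and for Hitchin systems of type A over an open set containing the elliptic locus by Toda \cite{Toda}.
In fiber dimension zero the expectation is Kawamata's conjecture \cite{Kawamata}, of which the derived McKay correspondence \cite{BKR} is a case.
Each of these constructions needs control of the singular fibers.

The closest result in K-theory is due to Groechenig and Shen \cite{GSh}.
They treat the $SL_n$ and $PGL_n$ Hitchin systems of Hausel and Thaddeus \cite{HT}, using Arinkin's kernel and a separate proof that the groups are torsion-free.
Their theorem involves a gerbe and is not a special case of ours.

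Integration methods need much less information about singular fibers.
They give the McKay correspondence for Betti and Hodge numbers \cite{Batyrev,DL,Yasuda}, and the equality of Hodge numbers for dual Hitchin systems \cite{GWZ,LW}.
Our strategy is modelled on these proofs.
The invariants they use agree on isogenous abelian varieties, whereas integral K-theory does not agree on isogenous families, so we have to use the duality itself.
For birational Calabi--Yau manifolds, integral cohomology was compared by McLean \cite{McLean} using Floer theory.

We borrow several further ideas.
That an Euler characteristic can detect torsion was observed by Gillet and Soul\'e \cite{GS} and by Ekedahl \cite{Ekedahl}.
Measures built from derived categories appear in \cite{BLL,BGLL}, and weight structures on K-theoretic motives in \cite{Tabuada}.
Stringy invariants were approached through weak factorization in \cite{BL,Aluffi}.
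Twisted forms enter the K-theory of torus torsors in the work of Merkurjev and Panin \cite{MP}.
Lemma \ref{lem:T} is a variant of Laumon's Fourier transform for $1$-motives \cite{Laumon}.

\section{Singular T-Duality: The Setup}

We work over $\C$.
A \emph{stack} is a separated Deligne--Mumford stack of finite type.
An \emph{orbifold} is a smooth connected stack with trivial generic stabilizer and quasi-projective coarse space.
Every orbifold has the form $X=[U/GL_N]$ with $U$ smooth and quasi-projective and the action linearized \cite{Kresch}.
Its K-theory is $K^*(X):=K^*_{U(N)}(U)$, a finitely generated $\Z/2$-graded group.
For a quotient $[V/G]$ by a finite group this is $K^*_G(V)$.

Throughout, we fix a quasi-projective variety $Q$ and a closed subset $Q_1\subseteq Q$.
For $X$ over $Q$ we put
\[
K^*_{Q_1}(X):=K^*\bigl(X,\,X\setminus X|_{Q_1}\bigr).
\]
The choice $Q_1=Q$ gives $K^*(X)$, and the projective case is $Q=*$.

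\begin{definition}
An orbifold $X$ is \emph{Calabi--Yau over $Q$} if it is proper over $Q$ and $\omega_X$ is trivial over each member of a Zariski open cover of $Q$.
Two such orbifolds $X$ and $\hat X$ are \emph{T-dual over $Q$} if there are a variety $B$, projective over $Q$, and an abelian scheme $A$ over a dense open subset of $B$ such that $X$ and $\hat X$ are birational over $Q$ to $A$ and to its dual $\hat A$.
\end{definition}

The definition only involves the generic fibers.
Its one consequence for the rest of the space is that the volume forms correspond.

\begin{lemma}\label{lem:forms}
Let $X$ and $\hat X$ be T-dual over $Q$, with trivial canonical bundles.
\begin{enumerate}
\item Regular functions and top forms on $X$ or $\hat X$ remain regular when pulled back along a dominant, generically finite rational map over $Q$ from a smooth stack.
\item If $\lambda\colon A\to\hat A$ is an isogeny, there are nowhere vanishing top forms $\Omega$ on $X$ and $\hat\Omega$ on $\hat X$ with $\lambda^*\hat\Omega=\Omega$.
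\end{enumerate}
\end{lemma}

\begin{proof}
By the valuative criterion of properness, the rational map extends over the generic point of any divisor after a ramified cover $z=w^e$.
A function or top form with a pole along $z=0$ still has a pole along $w=0$.
This gives (1).

Choose any nowhere vanishing forms $\Omega$ and $\hat\Omega$, and an isogeny $\lambda'$ with $\lambda'\lambda=n$.
By (1), $\lambda^*\hat\Omega=u\Omega$ and $\lambda'^*\Omega=u'\hat\Omega$, where $u$ is regular on $X$ and $u'$ is regular on $\hat X$.
Again by (1), $u$ and $\Omega$ are regular on $A$, and $u'$ is regular on $\hat A$.
Hence $u,u'\in\C(B)$ and $\Omega$ is translation invariant.
It follows that $uu'=n^g$, where $g$ is the fiber dimension.
The function $u=\lambda'^*u$ is also regular on $\hat X$, so it is a unit there.
Replace $\hat\Omega$ by $\hat\Omega/u$.
\end{proof}

\section{A K-Theoretic Euler Characteristic}

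Let $\mathbb A$ be the $\Q$-vector space with basis the isomorphism classes of indecomposable finitely generated $\Z/2$-graded abelian groups.
A finitely generated graded group $K^*$ has a class $[K^*]\in\mathbb A$, the sum of its indecomposable summands.
This class determines $K^*$ up to isomorphism.

A \emph{twisted stack} is a smooth stack $Z$ over $Q$ together with a torsion class $\alpha\in H^2(Z,\Gm)$.
We write $D(Z,\alpha)$ for the bounded derived category of twisted coherent sheaves, and omit $\alpha$ when it is trivial.
A \emph{kernel} between twisted stacks $Z'$ and $Z$ is a bounded complex of twisted coherent sheaves on $Z'\times Z$ whose support lies in $Z'\times_QZ$ and is proper over both factors.

\begin{theorem}\label{thm:chi}
One can assign to every twisted stack an element $\chi(Z,\alpha)\in\mathbb A$ with the following properties.
\begin{enumerate}
\item If $Z'\subseteq Z$ is a smooth closed substack, then $\chi(Z,\alpha)=\chi(Z',\alpha)+\chi(Z\setminus Z',\alpha)$.
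\item If $D(Z,\alpha)$ has a finite semi-orthogonal decomposition into categories $D(Z_i,\alpha_i)$ embedded by kernels, then $\chi(Z,\alpha)=\sum_i\chi(Z_i,\alpha_i)$.
\item If $Z$ is an orbifold that is proper over $Q$, then $\chi(Z)=[K^*_{Q_1}(Z)]$.
\end{enumerate}
\end{theorem}

The construction is given in Appendix \ref{appendix}; only these three properties are used in the meantime.
By (1), $\chi$ is additive over stratifications into smooth substacks, and so it satisfies inclusion--exclusion.
Let $V$ be a vector bundle of rank $r$ on $Z$, let $\cL$ be a line bundle, and let $\sqrt[r]{\cL}$ be the gerbe of its $r$-th roots.
The standard decompositions of the derived categories give
\begin{equation}\label{eq:bundles}
\chi(\mathbb P(V))=r\chi(Z),\qquad \chi(\sqrt[r]{\cL})=r\chi(Z),\qquad \chi(\cL\setminus 0)=0.
\end{equation}
The last identity follows from the first by removing two sections from $\mathbb P(\cL\oplus\cO)$.

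Now let a finite group $\Gamma$ act on a smooth stack $Z$ over $Q$.
An \emph{equivariant twist} $\alpha$ is a family of line bundles $\cL_\gamma$ with associative isomorphisms $\cL_\gamma\otimes\gamma_*\cL_\delta\cong\cL_{\gamma\delta}$.
The functors $\cL_\gamma\otimes\gamma_*$ define an action of $\Gamma$ on $D(Z)$.
For $H\subseteq\Gamma$, the $H$-equivariant objects form the derived category of a twisted stack $([Z/H],\alpha)$.

We shall want to discard the parts of $Z$ that are induced from proper subgroups, and the rational Burnside ring $\mathrm{Burn}(\Gamma)_\Q$ allows this.
Its elements are determined by their marks, that is, by their numbers of $H$-fixed points, and these can be prescribed freely on conjugacy classes of subgroups.
Let $e_\Gamma$ have mark $1$ at $\Gamma$ and mark $0$ at all proper subgroups.
Let $f_Z$ be the linear map on $\mathrm{Burn}(\Gamma)_\Q$ that sends a finite $\Gamma$-set $O$ to $\chi([(Z\times O)/\Gamma],\alpha)$.

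\begin{definition}
The \emph{primitive part} of $(Z,\alpha)$ is $\pp{Z,\alpha}_\Gamma:=f_Z(e_\Gamma)$.
\end{definition}

It is a fixed rational combination of the elements $\chi([Z/H],\alpha)$, and hence it is additive over invariant stratifications.

\begin{lemma}\label{lem:burnside}
\begin{enumerate}
\item If $Z$ has an equivariant map to $\Gamma/H$ with $H\ne\Gamma$, then $\pp{Z,\alpha}_\Gamma=0$.
\item There are $c_H\in\Q$, depending only on $\Gamma$, with $\chi([Z/\Gamma],\alpha)=\sum_Hc_H\pp{Z,\alpha}_H$.
\end{enumerate}
\end{lemma}

\begin{proof}
In (1), $f_Z$ factors through restriction to $H$, which kills $e_\Gamma$.
For (2), the marks of $\Ind_H^\Gamma e_H$ are non-zero exactly at the conjugates of $H$.
These elements therefore span the ring, and we can write $1=\sum c_H\Ind_H^\Gamma e_H$.
Now apply $f_Z$.
\end{proof}

\section{Fiber Dimension Zero}

A \emph{pair} $(Z,a)$ is an orbifold over $Q$ with a normal crossing divisor $\sum E_i$ whose components are smooth, together with rational numbers $a_i>0$.
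Its log canonical divisor is $K_Z+\sum(1-a_i)E_i$.
Two pairs are \emph{crepant birational} if they are proper over the same open subset of $Q$, are birational over it, and their log canonical divisors have the same pullback to a common resolution.
Here the canonical divisors are computed from the same rational top form.
Orbifolds that are crepant birational as pairs with empty divisor are called \emph{K-equivalent}.

Let $E_J^\circ$ be the locus lying on $E_i$ precisely for $i\in J$, and set
\[
I(Z,a):=\sum_J\frac{\chi(E_J^\circ)}{\prod_{j\in J}a_j}\in\mathbb A .
\]
Adding a component with $a_i=1$ does not change this element.

\begin{theorem}\label{thm:crepant}
Crepant birational pairs have the same invariant $I$.
\end{theorem}

\begin{proof}
We first check two elementary modifications.

Let $C\subset Z$ be a smooth connected substack of codimension $c$ that has normal crossings with the divisor.
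Let $J$ index the components containing $C$, and put $k=|J|$.
On the blow-up of $C$, the crepant weight of the exceptional divisor is $a_0=c-k+\sum_{j\in J}a_j$.
Fix a stratum $C^\circ$ of $C$ with respect to the components outside $J$.
These components contribute the same factor before and after the blow-up, so we omit it.
Over $C^\circ$ the exceptional divisor is a $\mathbb P^{c-1}$-bundle, in which the $E_j$ with $j\in J$ cut out $k$ independent hyperplanes.
By \eqref{eq:bundles}, an intersection of $l$ of these has Euler characteristic $(c-l)\chi(C^\circ)$.
By inclusion--exclusion, the locus lying on exactly the hyperplanes in $J'\subseteq J$ has Euler characteristic $(c-k)\chi(C^\circ)$ if $J'=J$, has $\chi(C^\circ)$ if $|J\setminus J'|=1$, and has $0$ otherwise.
The contribution over $C^\circ$ is therefore
\[
\frac{c-k+\sum_{j\in J}a_j}{a_0\prod_{j\in J}a_j}\,\chi(C^\circ)=\frac{\chi(C^\circ)}{\prod_{j\in J}a_j},
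\]
as it was before.

Next take an $r$-th root of a component $E_i$.
Its crepant weight becomes $ra_i$, and every stratum in it is replaced by the gerbe of $r$-th roots of a line bundle.
By \eqref{eq:bundles} the two factors of $r$ cancel.

We use these modifications to remove the stabilizers.
By embedded resolution, after blow-ups as above we may assume that all points with non-trivial stabilizer lie on the divisor.
The stabilizer of a point acts on the normal lines of the components through it.
An element acting trivially on all of these lines fixes points outside the divisor, so it is trivial.
Hence all stabilizers are abelian.
Bergh's destackification theorem \cite[Theorem 1.2]{Bergh} applies to a smooth stack with diagonalizable stabilizers and a simple normal crossing divisor.
It provides a sequence of blow-ups and roots of the above kinds, after which the coarse space is smooth and the stack is a gerbe over an iterated root stack along a simple normal crossing divisor in that space.
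The gerbe is trivial here, because the generic stabilizer is.
Undoing the roots, we have replaced our pair by a crepant birational pair of varieties with the same invariant $I$.

Finally, consider two crepant birational pairs of varieties.
After further blow-ups, their divisors are the complements of a common open set.
Choose compatible smooth compactifications over a projective closure of $Q$.
By weak factorization \cite[Theorem 0.3.1]{AKMW}, the two are joined by blow-ups and blow-downs whose centers are smooth and have normal crossings with the boundary.
Moreover, each intermediate variety maps to one of the two ends.
Thus each one maps to the closure of $Q$, and its crepant weights over the given open subset of $Q$ are positive.
Restricting to that subset and applying the first calculation completes the proof.
\end{proof}

\begin{corollary}\label{cor:mckay}
If $X$ and $X'$ are K-equivalent orbifolds, proper over $Q$, then $K^*_{Q_1}(X)\cong K^*_{Q_1}(X')$.
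In particular, if $\Gamma\subset SL_n(\C)$ is finite and $Y\to\C^n/\Gamma$ is a projective crepant resolution, then $K^0(Y)\cong R(\Gamma)$ and $K^1(Y)=0$.
\end{corollary}

\begin{proof}
For the empty divisor, $I(X)=\chi(X)=[K^*_{Q_1}(X)]$.
For the last statement take $Q=Q_1=\C^n/\Gamma$ and compare $Y$ with $[\C^n/\Gamma]$.
\end{proof}

\section{Equivariant Torus Bundles}

The boundary strata of a toroidal compactification are bundles of algebraic tori, on whose characters a finite group acts.
In this section we compute their primitive parts.

Let $Z$ be a smooth $\Gamma$-variety over $Q$ and $L$ a lattice with $\Gamma$-action.
Let
\[
E=\Spec_Z\bigoplus_{\ell\in L}\cL_\ell
\]
be a $\Gamma$-equivariant principal bundle for the torus $T_L=\Hom(L,\Gm)$.
A cocycle $c\colon\Gamma\to L$ defines an equivariant twist $\alpha_c=(\cL_{c_\gamma})_\gamma$ on $Z$, and cohomologous cocycles give isomorphic twists.
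Let $I_\Gamma\subset\Q[\Gamma]$ be the augmentation ideal.

\begin{lemma}\label{lem:torus}
\begin{enumerate}
\item If $L^\Gamma\neq0$, then $\pp E_\Gamma=0$.
\item If $L\otimes\Q\cong I_\Gamma^{\oplus m}$ for some $m\geq 0$, then
\[
\pp E_\Gamma=\sum_{c\in H^1(\Gamma,L)}\pp{Z,\alpha_c}_\Gamma .
\]
\end{enumerate}
\end{lemma}

\begin{proof}
In (1), $T_L$ contains a copy of $\Gm$ fixed by $\Gamma$.
Each $[E/H]$ is then a principal $\Gm$-bundle, and \eqref{eq:bundles} applies.

For (2), let $\Pi=\Z[\Gamma]^m$ and let $\deg\colon\Pi\to\Z^m$ be the augmentation.
Embed $L$ equivariantly with finite index in the kernel of $\deg$.
The torus $T_\Pi$ acts on $E$ through $T_L$, and on $(\C^\Gamma\setminus0)^m$ coordinatewise.
Consider the smooth $\Gamma$-stack
\[
\bar E=\bigl[\bigl(E\times(\C^\Gamma\setminus0)^m\bigr)/T_\Pi\bigr].
\]
It is proper over $Z$, and its fiber is the quotient of $(\mathbb P^{|\Gamma|-1})^m$ by a finite abelian group.
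The locus where no coordinate vanishes is $E$.
Its complement is stratified by the set of vanishing coordinates.
This set is non-empty and contains no whole copy of $\Gamma$, so it is never $\Gamma$-stable.
Lemma \ref{lem:burnside}(1) gives $\pp E_\Gamma=\pp{\bar E}_\Gamma$.

Each $\pi\in\Pi$ defines a line bundle $\cO(\pi)$ on $\bar E$.
We choose signs so that $\cO(\ell)$ is the pullback of $\cL_\ell$ for $\ell\in L$.
The subcategory $\cO(\pi)\otimes D(Z)$ then depends only on the class of $\pi$ in $\Pi/L$.
The subcategories with
\[
\deg\pi\in\{0,\dots,|\Gamma|-1\}^m
\]
form Beilinson's semi-orthogonal decomposition of $D(\bar E)$.
Indeed, counting monomials shows that they are semi-orthogonal when ordered by degree, and orthogonal in equal degree.
The Koszul complexes on the $m$ sets of coordinates show that they generate.

The group $\Gamma$ permutes these subcategories and preserves degrees.
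For each $H\subseteq\Gamma$ we therefore obtain a decomposition of $D([\bar E/H])$.
It has one piece $D([(Z\times O)/H],\alpha_O)$ for each $\Gamma$-orbit $O$ of the above classes, where $\alpha_O$ is an equivariant twist.
By Lemma \ref{lem:burnside}(1), only fixed classes contribute to the primitive part.
For a fixed class, the twist is that of the cocycle $\gamma\mapsto\gamma\pi-\pi$.
It remains to consider the exact sequence
\[
0\to\Pi^\Gamma\to(\Pi/L)^\Gamma\to H^1(\Gamma,L)\to H^1(\Gamma,\Pi)=0 .
\]
The degree maps $\Pi^\Gamma$ isomorphically onto $|\Gamma|\Z^m$.
So every class in $H^1(\Gamma,L)$ has exactly one preimage whose degree lies in the given range.
\end{proof}

\section{Semistable Degenerations}

We next treat a single boundary stratum.
The following definition records the leading terms of Mumford's degeneration data along it.

\begin{definition}
Let $S$ be a smooth $\Gamma$-variety over $Q$ and $J$ a finite set.
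A \emph{degeneration datum} on $S$ consists of:
\begin{enumerate}
\item an abelian scheme $A_0\to S$, with dual $\hat A_0$ and Poincar\'e biextension $\cP$;
\item lattices $M,\hat M$ and homomorphisms $b\colon M\to A_0(S)$ and $\hat b\colon\hat M\to\hat A_0(S)$;
\item a bilinear map $\varphi\colon M\times\hat M\to\Z^J$ such that $\varphi_x:=\sum x_j\varphi_j$ is non-degenerate for all $x\in\R^J_{>0}$;
\item line bundles $\cN_j$ on $S$, for $j\in J$, and bimultiplicative isomorphisms
\[
\psi(m,\mu)\colon\cP\bigl(b(m),\hat b(\mu)\bigr)\cong\cN^{\varphi(m,\mu)},\qquad\text{where }\cN^\nu=\textstyle\bigotimes_j\cN_j^{\nu_j}.
\]
\end{enumerate}
All of this is $\Gamma$-equivariant, with $\Gamma$ acting trivially on $J$.
The \emph{dual datum} is obtained by exchanging $(A_0,M,b)$ with $(\hat A_0,\hat M,\hat b)$.
\end{definition}

Put $L=\hat M\oplus\Z^J$, and define line bundles on $A_0$ by
\[
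\cL_{(\mu,\nu)}=\cP\bigl(-,\hat b(\mu)\bigr)\otimes\cN^\nu .
\]
They define a principal $T_L$-bundle $E\to A_0$.
Let $m\in M$ act on $A_0$ by $z\mapsto z-b(m)$, and on $L$ by $m(\mu,\nu)=(\mu,\nu+\varphi(m,\mu))$.
Then $\psi$ gives isomorphisms $m_*\cL_\ell\cong\cL_{m\ell}$, so that $M\rtimes\Gamma$ acts on $E$.

The group $\cH=L\rtimes M$ is a discrete Heisenberg group, with multiplication
\[
(m,\mu,\nu)(m',\mu',\nu')=\bigl(m+m',\,\mu+\mu',\,\nu+\nu'+\varphi(m,\mu')\bigr).
\]
It acts on $D(A_0)$ by $\rho(m,\mu,\nu)=\cL_{(\mu,\nu)}\otimes m_*$, and this extends to an action of $\cH\rtimes\Gamma$.
A section $t$ of $\cH\rtimes\Gamma\to\Gamma$ therefore gives an affine action of $\Gamma$ on $A_0$ together with an equivariant twist.
We write $\pp{A_0,t}_\Gamma$ for its primitive part.
This depends only on the $\cH$-conjugacy class of $t$, and the set of such classes is denoted by $H^1(\Gamma,\cH)$.

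The next lemma is the only place where T-duality for smooth fibers is used.
As usual, it exchanges the bundle with the twist.

\begin{lemma}\label{lem:T}
Let $\hat\cH$ be the Heisenberg group of the dual datum. Then
\[
\sum_{t\in H^1(\Gamma,\cH)}\pp{A_0,t}_\Gamma=\sum_{t\in H^1(\Gamma,\hat\cH)}\pp{\hat A_0,t}_\Gamma .
\]
\end{lemma}

\begin{proof}
The multiplication in $\hat\cH$ is
\[
(\mu,m,\nu)(\mu',m',\nu')=\bigl(\mu+\mu',\,m+m',\,\nu+\nu'+\varphi(m',\mu)\bigr).
\]
One checks directly that $\theta(m,\mu,\nu)=(\mu,-m,\nu-\varphi(m,\mu))$ is a $\Gamma$-equivariant isomorphism $\cH\to\hat\cH$.

Let $\Phi\colon D(A_0)\to D(\hat A_0)$ be Mukai's equivalence \cite{Mukai}, with kernel $\cP$.
We write it as $(\Phi F)_y=\int_zF_z\otimes\cP(z,y)$.
For $h=(m,\mu,\nu)$, translating the variable and using the biextension structure and $\psi$ gives
\begin{align*}
(\Phi\rho(h)F)_y&=\int_zF_{z+b(m)}\otimes\cP\bigl(z,y+\hat b(\mu)\bigr)\otimes\cN^\nu\\
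&\cong(\Phi F)_{y+\hat b(\mu)}\otimes\cP\bigl(-b(m),y\bigr)\otimes\cN^{\nu-\varphi(m,\mu)}=(\hat\rho(\theta h)\Phi F)_y .
\end{align*}
These isomorphisms come from isomorphisms of line bundles on $A_0\times_S\hat A_0$.
Their compatibility with multiplication in $\cH$ is an identity between two such isomorphisms, so it can be tested along the zero section.
There it follows from the bimultiplicativity of $\psi$.
They are compatible with $\Gamma$ by naturality.

For every section $t$ and every $H\subseteq\Gamma$, the bundle $\cP$ thus descends to a kernel giving an equivalence
\[
D\bigl([A_0/H],t\bigr)\simeq D\bigl([\hat A_0/H],\theta t\bigr).
\]
Theorem \ref{thm:chi}(2) gives $\pp{A_0,t}_\Gamma=\pp{\hat A_0,\theta t}_\Gamma$, and we sum over $t$.
\end{proof}

We now add the combinatorial choice that determines a degenerate fiber.
Let $x\colon\Hom(L,\R)\to\R^J$ be restriction to $\Z^J$.
A fan $\Sigma$ in $\Hom(L,\R)$ is \emph{admissible} if it satisfies the following conditions:
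\begin{itemize}
\item it is invariant under $M\rtimes\Gamma$, with finitely many orbits, and its cones are smooth;
\item its support contains $x^{-1}(\R^J_{>0})$, and $x$ maps each ray non-trivially into $\R^J_{\geq0}$;
\item an element of $M\rtimes\Gamma$ that preserves a cone fixes it pointwise.
\end{itemize}
Let $\Sigma^\circ$ be the set of cones whose relative interior lies over $\R^J_{>0}$.
The group $M$ acts freely on $\Sigma^\circ$, because $\varphi_x$ is non-degenerate.
For $\sigma\in\Sigma^\circ$, let $\Gamma_\sigma\subset M\rtimes\Gamma$ be its stabilizer and put
\[
E_\sigma=\Spec_{A_0}\bigoplus_{\ell\in\sigma^\perp\cap L}\cL_\ell .
\]

Fix positive rational numbers $a_j$ for $j\in J$, and let $a=\sum a_jx_j$, a linear function on $\Hom(L,\R)$.
If $n_1,\dots,n_k$ are the primitive generators of $\sigma$, define
\[
w(\sigma)=\prod_i\frac1{a(n_i)}=\int_\sigma e^{-a},
\]
where the measure is normalized by the lattice in the span of $\sigma$.
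The \emph{weighted class} of the degenerate fiber is
\[
I(\Sigma,a)=\sum_{\sigma\in\Sigma^\circ/M\rtimes\Gamma}w(\sigma)\,\chi\bigl([E_\sigma/\Gamma_\sigma]\bigr).
\]

\begin{theorem}\label{thm:stratum}
If $\Sigma$ is admissible for a degeneration datum and $\hat\Sigma$ is admissible for its dual, then $I(\Sigma,a)=I(\hat\Sigma,a)$.
\end{theorem}

\begin{proof}
The disjoint union $Z=\coprod_{\sigma\in\Sigma^\circ/M}E_\sigma$ is a $\Gamma$-variety with a locally constant invariant weight $w$.
For a $\Gamma$-variety $V$ we write $\pp{Z\times V;w}$ for the weighted sum of the primitive parts of its pieces.
By Lemma \ref{lem:burnside}(2), it is enough to prove that $\pp{Z;w}=\pp{\hat Z;\hat w}$, for $\Gamma$ and for each of its subgroups.
The hypotheses pass to subgroups, so we need only treat $\Gamma$ itself.

\emph{Step 1: the cones that contribute.}
By Lemma \ref{lem:burnside}(1), only $\Gamma$-stable $M$-orbits of cones contribute.
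For a cone in such an orbit, $\Gamma_\sigma$ is the image of a section $s\colon\Gamma\to M\rtimes\Gamma$.
The conjugacy classes of sections form $H^1(\Gamma,M)$, and the centralizer of a section in $M$ is $M^\Gamma$.
So we sum over $s\in H^1(\Gamma,M)$, and over the cones fixed by $s$, taken modulo $M^\Gamma$.

Write $L_s$ for $L$ with $\Gamma$ acting through $s$.
Let $V_s\subseteq\Hom(L,\R)$ be the fixed subspace and $L_s^-=V_s^\perp\cap L$.
By admissibility, the fixed cones subdivide the part of $V_s$ that lies over $\R^J_{>0}$.
If such a cone does not span $V_s$, then $\sigma^\perp$ contains non-zero invariants, and the cone contributes nothing by Lemma \ref{lem:torus}(1).
If it does span, then $E_\sigma$ is the torus bundle $E_s\to A_0$ with character lattice $L_s^-$, which does not depend on $\sigma$.

\emph{Step 2: their total weight.}
The group $\Gamma$ acts trivially on the lattice $L_s/L_s^-$, and $L_s^-$ has no invariants.
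We therefore have an exact sequence
\begin{equation}\label{eq:les}
0\to L_s^\Gamma\to L_s/L_s^-\to H^1(\Gamma,L_s^-)\to H^1(\Gamma,L_s)\to0 .
\end{equation}
Let $d_s$ be the index of $L_s^\Gamma$ in $L_s/L_s^-$.
Since $H^1(\Gamma,\Z^J)=0$, the sequence $0\to\Z^J\to L_s^\Gamma\to\hat M^\Gamma\to0$ is exact as well.
Hence $L_s^\Gamma$ has a basis consisting of the $x_j$ and of lifts $y_k$ of a basis $\mu_k$ of $\hat M^\Gamma$.
These are coordinates on $V_s$, and $dx\,dy$ is $d_s$ times the measure used to define $w$.
An element $m\in M^\Gamma$ fixes $x$ and translates $y_k$ by $\pm\varphi_x(m,\mu_k)$.
The spanning cones, modulo $M^\Gamma$, thus have total weight $v/d_s$, where
\[
v=\int_{\R^J_{>0}}\bigl|\det\bigl(\varphi_x\colon M^\Gamma\times\hat M^\Gamma\to\R\bigr)\bigr|\,e^{-a(x)}\,dx .
\]
The number $v$ does not depend on $s$, and it is the same for the dual datum.

\emph{Step 3: the torus bundles.}
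Let $W$ be the sum of the non-trivial irreducible summands of $\hat M\otimes\Q$.
Then $L_s^-\otimes\Q\cong W$ for every $s$.
The dual datum has the same $W$, because $\varphi_x$ is non-degenerate and rational representations of $\Gamma$ are self-dual.
Choose a $\Gamma$-lattice $L'$ with $W\oplus(L'\otimes\Q)\cong I_\Gamma^{\oplus m}$.
Lemma \ref{lem:torus}(2) applies to $E_s\times T_{L'}$, and cocycles in $L'$ give trivial twists.
Using \eqref{eq:les}, we find
\[
\pp{E_s\times T_{L'}}_\Gamma=|H^1(\Gamma,L')|\;d_s\sum_{c\in H^1(\Gamma,L_s)}\pp{A_0,(s,c)}_\Gamma ,
\]
where $(s,c)$ is the section $\gamma\mapsto c_\gamma s(\gamma)$ of $\cH\rtimes\Gamma$.

The pairs $(s,c)$ represent each element of $H^1(\Gamma,\cH)$ exactly once.
To see this, we must check that the centralizer $M^\Gamma$ of $s$ acts trivially on $H^1(\Gamma,L_s)$.
It changes a cocycle by a cocycle with values in $\Z^J$.
This is a homomorphism from a finite group to $\Z^J$, so it vanishes.
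Together with Steps 1 and 2, which are unaffected by the factor $T_{L'}$, this gives
\[
\pp{Z\times T_{L'};w}=|H^1(\Gamma,L')|\;v\sum_{t\in H^1(\Gamma,\cH)}\pp{A_0,t}_\Gamma .
\]
Lemma \ref{lem:T} now shows that
\begin{equation}\label{eq:withT}
\pp{Z\times T_{L'};w}=\pp{\hat Z\times T_{L'};\hat w}.
\end{equation}

\emph{Step 4: removing the auxiliary torus.}
Choose a $\Gamma$-lattice $L''\subset W$ of full rank, and apply \eqref{eq:withT} to the datum pulled back to $S\times T_{L''}$.
We obtain
\[
\pp{Z\times T_{L''\oplus L'};w}=\pp{\hat Z\times T_{L''\oplus L'};\hat w}.
\]
By Lemma \ref{lem:torus}(2), applied to trivial bundles, the two sides are $|H^1(\Gamma,L''\oplus L')|$ times $\pp{Z;w}$ and $\pp{\hat Z;\hat w}$.
We can divide by this number in $\mathbb A$.
\end{proof}

\section{The General Case: Arbitrary Singular Fibers}

Theorem \ref{thm:crepant} allows us to replace $X$ and $\hat X$ by any convenient models, provided that we keep track of the zeros of the volume form.
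We use toroidal compactifications.
The following statement collects what we need from that theory; see \cite[Chapters III and VI.1]{FC}, and \cite{Pink,Lan} for polarizations that are not principal.

\begin{proposition}\label{prop:toroidal}
Let $B$ be projective over $Q$, and let $A$ be an abelian scheme over a smooth dense open subset $B^\circ\subseteq B$, with a polarization $\lambda\colon A\to\hat A$.
After shrinking $B^\circ$, there are a finite group $G$ and projective $G$-morphisms of smooth varieties
\[
Y\xrightarrow{\ f\ }\tilde B\xleftarrow{\ \hat f\ }\hat Y,
\]
with $\tilde B$ projective over $Q$, and an invariant divisor $D=\sum D_j$ on $\tilde B$, such that the following hold.
\begin{enumerate}
\item We have $[(\tilde B\setminus D)/G]=B^\circ$, and over this set $[Y/G]$ and $[\hat Y/G]$ are $A$ and $\hat A$. The divisor $D$ and its reduced preimages have normal crossings and smooth components on the quotient stacks.
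\item There is a line bundle $\varepsilon$ on $\tilde B$ such that the log canonical bundles of $Y$ and $\hat Y$ are the pullbacks of $\omega_{\tilde B}(D)\otimes\varepsilon$. These identifications are compatible with $\lambda^*$.
\item Each stratum of $[\tilde B/G]$ has the form $[S/\Gamma]$, where $S$ carries a degeneration datum and $J$ indexes the components of $D$ through the stratum. For some admissible fan $\Sigma$, the strata of $[Y/G]$ over it are the $[E_\sigma/\Gamma_\sigma]$ with $\sigma\in\Sigma^\circ/M\rtimes\Gamma$. The boundary components through such a stratum correspond to the generators $n_i$ of $\sigma$, and $f^*D_j$ has multiplicity $x_j(n_i)$ along them. The same holds for $\hat Y$, with the dual datum and some admissible fan $\hat\Sigma$.
\end{enumerate}
\end{proposition}

\begin{proof}
We explain how this follows from the references.
Let $G$ be the Galois group of a cover of $B^\circ$ on which $A$ and $\hat A$ acquire full level structures of level at least $3$.
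The cover maps equivariantly to the corresponding Siegel modular varieties.
These varieties and their universal abelian schemes have compatible projective toroidal comp\-act\-if\-ic\-at\-ions, invariant under change of level structure.
By equivariant resolution, we can compactify the cover over $Q$ to a smooth $\tilde B$ to which both classifying maps extend and whose boundary is as in (1).

Pull back the compactified universal families and normalize.
The results are toroidal over $(\tilde B,D)$.
Barycentric subdivision followed by equivariant toric resolution \cite{AW} makes them smooth, and ensures that an element preserving a cone fixes it pointwise.
This gives (1).

The relative logarithmic differentials of such a model are pulled back from the invariant differentials of the semi-abelian extension of $A$.
The polarization extends to an isogeny of semi-abelian schemes, which is \'etale in characteristic zero.
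This gives (2).

Along a stratum, the semi-abelian extensions of $A$ and $\hat A$ are extensions of dual abelian schemes by tori.
The monodromy of their character lattices $\hat M$ and $M$ preserves a positive definite form.
It is therefore trivial on a finite Galois cover $S$ of the stratum.
The extension classes are $\hat b$ and $b$.
The periods form a bimultiplicative trivialization of $(b\times\hat b)^*\cP$ away from $D$, with order $\varphi_j$ along $D_j$ and with leading term $\psi$; here $\cN_j$ is the conormal bundle of $D_j$.
Passing to the dual abelian scheme transposes these data.
In Mumford's construction, the fiber over $S$ is the quotient by $M$ of the union of the orbit bundles $E_\sigma$, for $\sigma\in\Sigma^\circ$.
This gives (3).
\end{proof}

\begin{theorem}\label{thm:main}
Let $X$ and $\hat X$ be Calabi--Yau orbifolds that are T-dual over a quasi-projective variety $Q$.
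Then, for every closed subset $Q_1\subseteq Q$, there is an isomorphism of $\Z/2$-graded abelian groups
\[
K^*_{Q_1}(X)\cong K^*_{Q_1}(\hat X).
\]
In particular $K^*(X)\cong K^*(\hat X)$.
\end{theorem}

\begin{proof}
By Theorem \ref{thm:chi}(3), we must prove that $\chi(X)=\chi(\hat X)$.
By inclusion--exclusion, it suffices to prove this over each open subset $Q'\subseteq Q$ over which both canonical bundles are trivial.
We restrict all spaces to $Q'$, but continue to use the Euler characteristic defined over $Q$.

Choose a polarization $\lambda$, and forms $\Omega$ and $\hat\Omega$ as in Lemma \ref{lem:forms}.
The form $\Omega$ is regular and translation invariant on $A$.
After shrinking $B^\circ$, we may assume that it vanishes nowhere on $A$.
Now take the models of Proposition \ref{prop:toroidal}, with $Q'$ in place of $Q$.

By Lemma \ref{lem:forms}(1), $\Omega$ is regular on $Y$.
It is therefore the pullback of a section $\eta$ of $\omega_{\tilde B}(D)\otimes\varepsilon$, whose divisor has the form $\sum a_jD_j$.
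Since $\lambda^*\hat\Omega=\Omega$, the form $\hat\Omega$ is the pullback of the same section $\eta$.
Along the boundary component of $Y$ with generator $n$, the form $\Omega$ vanishes to order
\[
\sum_ja_jx_j(n)-1=a(n)-1 .
\]
This order is non-negative, and every $D_j$ is dominated by some boundary component.
Hence all $a_j$ are positive.

The orbifold $[Y/G]$ with the weights $a(n)$ is thus a pair, and its log canonical divisor computed from $\Omega$ is zero.
So is the canonical divisor of $X$.
The two are crepant birational, and Theorem \ref{thm:crepant} gives $\chi(X)=I([Y/G],a)$.
Group the strata of $[Y/G]$ according to the stratum $[S/\Gamma]$ over which they lie.
By Proposition \ref{prop:toroidal}(3),
\[
\chi(X)=\sum_{[S/\Gamma]}I(\Sigma_S,a),\qquad\text{and in the same way}\qquad\chi(\hat X)=\sum_{[S/\Gamma]}I(\hat\Sigma_S,a).
\]
These sums agree term by term by Theorem \ref{thm:stratum}.
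This includes the open stratum, for which $J=\emptyset$ and $M=\hat M=0$.
\end{proof}

\section{Examples}

The first example illustrates the calculation on a stratum.
The others are applications of the main theorem.

\begin{example}
Consider a family of Kodaira fibers of type $I_n$ over $S$.
Here $A_0=S$, $M=\hat M=\Z$, $\varphi(m,\mu)=nm\mu$ and $a=1$.
If $\Gamma$ is trivial, then $v=\int_0^\infty nxe^{-x}dx=n$, and the weighted class is $n\chi(S)$.
Now let $\Gamma=\Z/2$ act by $-1$ on both lattices, so that the monodromy reflects the cycle of curves.
Then $v=1$, and $H^1(\Gamma,\cH)$ consists of the pairs $(m,\mu)\in(\Z/2)^2$ with $nm\mu$ even.
There are four such pairs for even $n$ and three for odd $n$.
Geometrically, for odd $n$ the reflection fixes one node, which contributes one term, and one component, which contributes two.
\end{example}

\begin{example}
Let $X\to B$ and $\hat X\to B$ be proper Lagrangian fibrations of algebraic symplectic orbifolds over a quasi-projective base, and suppose that their generic fibers are dual abelian varieties.
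The symplectic forms trivialize the canonical bundles, so Theorem \ref{thm:main} applies with $Q=B$.
Thus $K^*(X)\cong K^*(\hat X)$, and for every point $q\in B$ we have
\[
K^*(X,X\setminus X_q)\cong K^*(\hat X,\hat X\setminus\hat X_q).
\]
By Poincar\'e duality these are the K-homology groups of the two fibers over $q$, however singular they are.
For instance, Hitchin systems for Langlands dual groups are generically dual \cite{DP}.
Whenever the moduli spaces in question are symplectic orbifolds with rational sections, the theorem applies over the whole base, including the nilpotent cone.
\end{example}

\begin{example}\label{ex:kernel}
Let $X$ be a projective Calabi--Yau manifold whose generic fiber over some base is an abelian variety $A$.
Suppose that a finite group $\Gamma$ acts on $X$, and acts on $A$ as the group of translations by the kernel of a polarization.
Then $A/\Gamma\cong\hat A$, so $[X/\Gamma]$ is T-dual to $X$.
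We conclude that
\[
K^*_\Gamma(X)\cong K^*(X),
\]
whether or not the action has fixed points.

The Gross--Popescu threefold fibered in $(1,8)$-polarized abelian surfaces is of this kind \cite{GP}.
It is simply connected, and $\Gamma=(\Z/8)^2$ acts freely.
Hence $H^2(X/\Gamma;\Z)$ has torsion and $H^2(X;\Z)$ has none, so K-theory cannot be replaced by cohomology in Theorem \ref{thm:main}.
In this particular case the isomorphism also follows from a known derived equivalence \cite{Schnell}.
\end{example}

\appendix
\section{Construction of the Euler Characteristic}\label{appendix}

Here we prove Theorem \ref{thm:chi}.
The argument adapts the weight complexes of Gillet and Soul\'e \cite{GS} to K-theory; compare \cite{Tabuada}.
We use the following two results.

\begin{itemize}
\item (Bondarko \cite[Theorems 4.3.2 and 5.3.1]{Bondarko})
Let $\mathcal T$ be an idempotent complete triangulated category that is generated, as a thick subcategory, by an additive subcategory $\mathcal C$.
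Suppose that $\Hom(P,P'[i])=0$ for all $P,P'\in\mathcal C$ and $i>0$.
Then $K_0(\mathcal T)$ is the direct sum Grothendieck group of the idempotent completion of $\mathcal C$.
\item (Blanc \cite{Blanc}; Halpern-Leistner and Pomerleano \cite{HLP})
There is a localizing invariant $K^{\mathrm{top}}$ of $\C$-linear dg categories with the following property.
Let $G$ be a reductive group with maximal compact subgroup $G_c$, and let $U$ be a smooth quasi-projective variety with linearized $G$-action.
Then $K^{\mathrm{top}}(D([U/G]))$ is the $G_c$-equivariant K-theory spectrum of $U$, compatibly with pullbacks.
\end{itemize}

\subsection{The module of a twisted stack}

Let $\mathcal C$ be the class of smooth stacks that are proper over $Q$ and are finite disjoint unions of quotients $[U/G]$ as above.
For $P\in\mathcal C$ and a twisted stack $(Z,\alpha)$, let $h_{Z,\alpha}(P)$ be the connective algebraic K-theory spectrum of the dg category of objects of $D(P\times Z,\alpha)$ supported on $P\times_QZ$.
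By d\'evissage, this is the G-theory of twisted coherent sheaves on $P\times_QZ$.

Convolution over $P$ preserves coherence, since $P$ is smooth and is proper over $Q$.
It corresponds to composition of functors.
It therefore makes $\mathcal C$ a category enriched in spectra, with mapping spectra $h_{P'}(P)$, and it makes $h_{Z,\alpha}$ a $\mathcal C$-module.
Kernels induce maps of modules.
Two facts follow, and both can be checked by evaluating on each $P$.
\begin{enumerate}
\item[(a)] For a smooth closed substack $Z'\subseteq Z$, Quillen's localization theorem gives a cofiber sequence $h_{Z',\alpha}\to h_{Z,\alpha}\to h_{Z\setminus Z',\alpha}$.
\item[(b)] A semi-orthogonal decomposition by kernels induces one of $D(P\times Z,\alpha)$. The embeddings and their adjoints preserve the support condition. By additivity, $h_{Z,\alpha}\simeq\bigoplus_ih_{Z_i,\alpha_i}$.
\end{enumerate}

Let $\mathcal T$ be the thick subcategory of modules generated by the $h_P$ with $P\in\mathcal C$.

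\begin{lemma}
Every $h_{Z,\alpha}$ lies in $\mathcal T$.
\end{lemma}

\begin{proof}
The class $\alpha$ comes from a $\mu_n$-gerbe on $Z$, and $D(Z,\alpha)$ is an orthogonal summand of the derived category of this gerbe.
By (b), we may assume that $\alpha$ is trivial.
We use induction on $\dim Z$.
A dense open substack of $Z$ is a disjoint union of quotients $[U/G]$ with $U$ smooth and affine and $G$ finite \cite[Th\'eor\`eme 6.1]{LMB}.
Each $U$ has a smooth equivariant compactification $\bar U$ that is projective over $Q$, and $[\bar U/G]$ lies in $\mathcal C$.
The complements of these open sets, in $Z$ and in $[\bar U/G]$, can be stratified by smooth stacks of smaller dimension.
Now apply (a).
\end{proof}

\subsection{Passing to topological K-theory}

The mapping spectra of $\mathcal C$ are connective.
By the Yoneda lemma, $\Hom(h_P,h_{P'}[i])$ vanishes for $i>0$ and is $G_0(P\times_QP')$ for $i=0$.
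So Bondarko's theorem applies to $\mathcal T$.

For $P\in\mathcal C$, let $D_{Q_1}(P)\subseteq D(P)$ consist of the objects supported over $Q_1$.
By localization and the comparison theorem, the homotopy groups of $K^{\mathrm{top}}(D_{Q_1}(P))$ are $K^*_{Q_1}(P)$.
They are finitely generated.
A kernel from $P$ to $P'$ maps $D_{Q_1}(P)$ to $D_{Q_1}(P')$.
By additivity, the induced map on $K^{\mathrm{top}}$ depends only on the class of the kernel in $G_0(P\times_QP')$.

Thus $h_P\mapsto K^*_{Q_1}(P)$ is an additive functor to finitely generated graded groups, and it extends to the idempotent completion.
By Bondarko's theorem it induces a homomorphism $K_0(\mathcal T)\to\mathbb A$.
We define $\chi(Z,\alpha)$ to be the image of $[h_{Z,\alpha}]$.
Properties (1) and (2) of Theorem \ref{thm:chi} follow from (a) and (b).
Property (3) holds because an orbifold that is proper over $Q$ belongs to $\mathcal C$. \qed

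\end{document}
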